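\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{Classification of scalar quantum field theories over the $p$-adics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abdesselam, Chandra and Guadagni constructed a non-Gaussian scale invariant field over $\mathbb{Q}_p^3$ from a weakly coupled quartic potential. We ask which other scalar theories exist when the bare potential is arbitrary: not small, not polynomial and not even. At and above the upper critical dimension we prove, for every $p$, that all continuum limits are Gaussian. Slightly below it we prove, again for every $p$, that their fixed point is the only non-Gaussian one. At any distance below it, apart from a discrete set of values, we find all fixed points of the renormalization group for all but finitely many $p$. There is exactly one for each multicritical order allowed by power counting. We compute their spectra of scaling dimensions to leading order and determine the flows among them. Triviality follows from an extremal property: no single-spin law is more strongly coupled than that of Ising. The classification follows from the fact that, for large $p$, fixed points concentrate on Gauss--Hermite quadrature rules.
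\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wilson's theory of the renormalization group (RG) makes two kinds of assertions~\cite{WK}. The first is that certain non-Gaussian fixed points exist. The second is that there are no others. For one scalar field the expected list contains the massless and the infinitely massive Gaussian fields, and one fixed point for each monomial $\phi^4,\phi^6,\ldots$ which is relevant by power counting. It is the second assertion which explains universality, and which forbids an interacting scalar field in four dimensions.

Rigorous work has mostly concerned the first assertion. In~\cite{ACG}, Abdesselam, Chandra and Guadagni constructed a scale invariant field over $\mathbb{Q}_p^3$ of dimension $[\phi]=\frac{3-\epsilon}{4}$, for small $\epsilon>0$, and proved that its square has an anomalous dimension. Their universality statement allows the bare quartic coupling to vary in an interval of length of order $\epsilon^{3/2}$. The general problem, as formulated in~\cite{A}, is to describe all the limits which arise when the bare parameters are chosen freely. This article addresses that problem for the $p$-adic model, with no restriction on the bare potential.

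The RG of this model is that of Dyson's hierarchical model~\cite{Dyson}. Its non-Gaussian fixed point was constructed for small $\epsilon$ by Bleher and Sinai~\cite{BS}, Collet and Eckmann~\cite{CE}, and Gaw\c{e}dzki and Kupiainen~\cite{GK2}; see the review~\cite{Bleher}. Koch and Wittwer~\cite{KW1,KW2} constructed it at the parameters of the three-dimensional short-range model. Multicritical fixed points were constructed by Felder~\cite{Felder} for the continuous analogue of the recursion, and computed numerically for the recursion itself in~\cite{PPW}. These works do not exclude further fixed points of the hierarchical RG.

Triviality has likewise been proved only for particular potentials. On $\mathbb{Z}^d$, the theorems of Aizenman~\cite{Aiz}, Fr\"ohlich~\cite{Fro}, and Aizenman and Duminil-Copin~\cite{AD} rely on correlation inequalities for Ising and $\phi^4$ spins and their relatives~\cite{SG}. For hierarchical models there are weak coupling results~\cite{GK1,Hosaka}. There is also the computer-aided theorem of Hara, Hattori and Watanabe~\cite{HHW} on the critical Ising model with blocks of two spins. None of this covers a general potential with several wells.

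We prove three theorems, stated in \S\ref{results}. Let $\epsilon=d-4[\phi]$. For $\epsilon\le0$, every continuum limit is Gaussian, whatever the bare potentials. For small $\epsilon>0$, the fixed point of~\cite{ACG} is the only non-Gaussian one. For any $\epsilon$ such that $d/[\phi]$ is not an integer, and for $p$ large, Wilson's list is exactly right. In all three regimes, every scaling limit and the short distance limit of every continuum theory belong to the list.

Here is the idea behind triviality. The difference between any measure and a measure with two atoms changes sign at most four times, and the RG cannot increase this number. We compare an arbitrary trajectory with an Ising trajectory tuned to have the same first three moments at the final scale. The Ising one then has the smaller Laplace transform, which means that it is the more strongly coupled. It remains to show that its coupling tends to zero, also when $\epsilon=0$. We deduce this from a maximum principle: the susceptibility is a convex function of the squared magnetization.

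For large $p$ the mechanism is different. One RG step multiplies the $j$-th cumulant by about $p^{d-j[\phi]}$. If the first cumulant which differs from its Gaussian value is relevant, the potential is close to a huge polynomial of that degree, and the spin concentrates on its minima. A polynomial of degree $2k$ has at most $k$ minima. The only measure with at most $k$ atoms whose first $2k-1$ moments are Gaussian is the Gauss--Hermite rule.

Several tools are classical. Sign changes are counted as in Karlin's book~\cite{Karlin} and in Matano's work on parabolic equations~\cite{Matano}. The extremality of atomic measures is Markov--Krein theory~\cite{KS}. Variance functions come from the theory of exponential families~\cite{Morris}. Our Lyapunov function is that of the nonlinear power method~\cite{Boyd}. The passage between the forms of the RG in \S\ref{prelim} is well known~\cite{KW2}, and trajectories are found as fixed points in a space of sequences, as in~\cite{ACG}.

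We should say what is not proved. The classification remains open for small $p$ when $\epsilon$ is positive and not small, and for large $p$ when $d/[\phi]$ is an integer greater than $4$. We do not construct the trajectories which leave the massless Gaussian fixed point. We work with effective single-spin laws and RG eigenvalues, and do not repeat the passage to composite field correlations made in~\cite{ACG}. Nothing is claimed for fields over $\R^d$.

\section{Preliminaries}\label{prelim}

\subsection{The RG as a map on single-spin laws}

Let $p$ be a prime, $d\ge1$ and $0<[\phi]<d/2$. We write
\[
N=p^d,\qquad \lambda=p^{-[\phi]},\qquad b=N\lambda^2>1,\qquad \sigma^2=1-b^{-1},\qquad \epsilon=d-4[\phi],
\]
so that $N\lambda^4=p^{\epsilon}$. The standard Gaussian measure on $\R$ is $\gamma$, and point masses count as Gaussian. For a probability measure $\nu$ we denote the cumulants by $\kappa_j$ and set
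\[
L_\nu(t)=\int e^{tx}\,\dd\nu(x),\qquad \Psi_\nu(t)=\log L_\nu(t)-\tfrac12t^2 .
\]

The Gaussian field of~\cite{ACG} with unit cut-off is, on each block of $N$ unit cells, of the form $\lambda\phi+\zeta_i$. Here $\phi$ is the coarse field and $\zeta$ is a standard Gaussian vector conditioned to have zero sum. One RG step replaces a local potential $V$ by $V'$, where $e^{-V'(\phi)}\propto{\bf E}\prod_{i=1}^Ne^{-V(\lambda\phi+\zeta_i)}$. The transformation of~\cite{ACG}, with $L=p^l$, consists of $l$ such steps.

We encode $V$ by the probability measure $\nu\propto e^{-V}\gamma$. Let $\mathsf{C}\nu$ be the law of $(X_1+\cdots+X_N)/(N\lambda)$, for independent $X_i$ with law $\nu$. Since $\sum(x_i-\lambda\phi)^2=\sum x_i^2-b\phi^2$ when $\sum x_i=N\lambda\phi$, the RG step becomes
\begin{equation}\label{RG}
RG\,\nu=Z(\nu)^{-1}\,e^{(b-1)x^2/2}\,\mathsf{C}\nu .
\end{equation}
This is Dyson's recursion. We use it for \emph{every} probability measure $\nu$ whose normalization $Z(\nu)$ is finite. From $tx\le\frac{t^2}{2(b-1)}+\frac{(b-1)x^2}{2}$ we get
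\begin{equation}\label{subG}
\log L_\nu(t)\le \frac{t^2}{2\sigma^2}+\frac1N\log Z(\nu).
\end{equation}

Tilting $\nu$ by $e^{hx}$ and translating it by $a$ has the same effect on $RG\,\nu$, with $(h,a)$ replaced by $(N\lambda h+(b-1)a/\lambda,\ a/\lambda)$. This linear map is invertible. Hence tilts and translations of the last term of a trajectory can be carried back to all earlier terms. On Gaussian measures the variance evolves by $1/v'-1=b(1/v-1)$. The only Gaussian fixed points are $\gamma$, the massless field, and $\delta_0$, the high temperature fixed point.

\subsection{Continuum limits}

A \emph{trajectory} is a sequence with $\nu_{n+1}=RG\,\nu_n$. A \emph{continuum limit} is a trajectory indexed by $n\le0$.

\begin{Lemma}\label{closed}
If $\nu^i\to\nu$ and $RG\,\nu^i\to\nu'$ weakly, then $Z(\nu^i)\to Z(\nu)<\infty$ and $\nu'=RG\,\nu$.
\end{Lemma}

\pf The measures $Z(\nu^i)RG\,\nu^i$ converge vaguely to $e^{(b-1)x^2/2}\mathsf{C}\nu$. Testing against a compactly supported continuous $f$ with $\int f\dd\nu'>0$ shows that $Z(\nu^i)$ has a finite limit. The rest follows. \qed

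\medskip
This justifies the terminology. Choose an arbitrary bare law $\nu^{(r)}$ for each cut-off $r$. If the effective laws $RG^{n-r}\nu^{(r)}$ converge for every $n\le 0$ as $r\to-\infty$, then their limits form a continuum limit. In a finite volume, the field averaged over blocks of scale $n$ has as its law a product of copies of $\nu_n$, multiplied by the exponential of a fixed quadratic form. So if the $\nu_n$ are Gaussian, the field is Gaussian.

\subsection{The smoothed form}

To $\nu$ we associate the law $\mu$ of $\sigma X+b^{-1/2}Y$, where $X$ and $Y$ are independent with laws $\nu$ and $\gamma$. Then $\Psi_\mu(t)=\Psi_\nu(\sigma t)$, so $\mu$ determines $\nu$. Completing the square shows that (\ref{RG}) is equivalent to
\begin{equation}\label{RGmu}
\mu'(\dd x)=\sqrt b\,Z(\nu)^{-1}\,e^{N\Psi_\mu(\lambda x)}\,\gamma(\dd x).
\end{equation}
We use the words trajectory and fixed point for $\mu$ as well. If $F=e^\Phi$ is a positive multiple of $e^{\Psi_\mu}$, then the corresponding function for $\mu'$ is a multiple of
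\begin{equation}\label{RGF}
\mathcal{R}F=T(F^N),\qquad{\rm where}\quad TG(t)=\int G(\lambda(t+z))\,\gamma(\dd z).
\end{equation}
The Mehler operator $T$ is self-adjoint on $L^2(\gamma_*)$, where $\gamma_*$ is the centered Gaussian of variance $\lambda^2/(1-\lambda^2)$. Its eigenvalues are $\lambda^j$, $j\ge0$. At a fixed point we always normalize $F$ so that $\mathcal{R}F=F$.

By (\ref{RGmu}), a small perturbation $h$ of the potential of a fixed point $\mu$ is mapped, modulo constants, to $N{\bf P}h$, where
\[
{\bf P}h(x)=L_\mu(\lambda x)^{-1}\int h(y)\,e^{\lambda xy}\,\mu(\dd y).
\]
This Markov operator is self-adjoint and positive on $L^2(L_\mu(\lambda x)\mu(\dd x))$. We write its eigenvalues as $p^{-\Delta_n}$ with $0=\Delta_0\le\Delta_1\le\cdots$. The $\Delta_n$ are the \emph{scaling dimensions}, and the RG eigenvalues are $p^{d-\Delta_n}$. A direction $n\ge1$ is relevant if $\Delta_n<d$ and marginal if $\Delta_n=d$. At $\gamma$ one has $\Delta_n=n[\phi]$.

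\subsection{Two classical results}

The Laplace transform diminishes variation~\cite[Ch.~5]{Karlin}. Namely, the transform of a signed measure has no more sign changes than the measure. If the two numbers are equal, the signs occur in the same order.

We also use Gauss quadrature~\cite{Szego}. Let $\mu$ have infinite support and finite moments. There is a unique measure with at most $k$ atoms which has the same moments up to order $2k-1$. It has exactly $k$ atoms, and its Laplace transform is less than $L_\mu(t)$ for $t\ne0$. For $\mu=\gamma$ we call it $\gamma_k$. Its atoms $x_1<\cdots<x_k$ are the zeros of the monic Hermite polynomial $H_k$, and $\Psi_{\gamma_k}(t)=-\frac{k!}{(2k)!}t^{2k}+O(t^{2k+2})$.

\section{Formal statement of the results}\label{results}

\begin{Theorem}\label{thm1}
If $\epsilon\le0$, then for every $p$, every continuum limit consists of Gaussian measures. In particular $\gamma$ and $\delta_0$ are the only fixed points.
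\end{Theorem}

\begin{Theorem}\label{thm2}
For every $p$ and $d$ there is $\epsilon_0>0$ such that, for $0<\epsilon\le\epsilon_0$, there is at most one fixed point besides $\gamma$ and $\delta_0$.
\end{Theorem}

For $d=3$ the fixed point of~\cite{ACG} is a non-Gaussian periodic point of (\ref{RG}). Periodic points are fixed by Proposition~\ref{grad} below, so it is the fixed point of Theorem~\ref{thm2}.

\begin{Theorem}\label{thm3}
Suppose $d/[\phi]$ is not an integer, and let $k_*=\lfloor d/(2[\phi])\rfloor$. For all sufficiently large $p$ the following hold.
\begin{enumerate}
\item There are exactly $k_*+1$ fixed points: $\gamma$, $\nu^*_1=\delta_0$, and non-Gaussian ones $\nu^*_2,\ldots,\nu^*_{k_*}$. They are even, and $\nu^*_k\to\gamma_k$ as $p\to\infty$.
\item For each fixed $n$, the scaling dimensions at $\nu_k^*$ satisfy
\[
\Delta_n=n[\phi]+\lfloor n/k\rfloor\,(d-2k[\phi])+O(1/\log p).
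\]
There are exactly $2k-1$ relevant directions and no marginal one.
\item Each $\nu_k^*$ is the scaling limit of a spin model with $k$ states: $RG^n\rho\to\nu_k^*$ for some $\rho$ with $k$ atoms.
\item Let $j\neq k$. A trajectory $(\nu_n)_{n\in\mathbb{Z}}$ with limits $\nu_k^*$ at $-\infty$ and $\nu_j^*$ at $+\infty$ exists if and only if $j<k$.
\end{enumerate}
\end{Theorem}

For $d=3$, $0<\epsilon<1$ and $\epsilon\ne\frac35$, there is thus a single non-Gaussian fixed point when $p$ is large. Its anomalous dimension is $\eta_{\phi^2}=2(\Delta_2-2[\phi])=2\epsilon+O(1/\log p)$. In the opposite regime, $\epsilon\to0$ with $p$ fixed, it is $\frac23\epsilon+o(\epsilon)$ by~\cite{ACG}.

\begin{Corollary}\label{cor}
In the setting of any of the three theorems, every tight trajectory $(\nu_n)_{n\ge0}$ converges to one of the listed fixed points. So does every continuum limit as $n\to-\infty$.
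\end{Corollary}

\section{Preliminary estimates and the gradient property}

All functions $\Phi$ below are such that $\Phi+t^2/2$ is convex. Suppose a family of them is locally uniformly bounded above, and each is at least $-\log2$ somewhere in a fixed interval. Then the family is precompact for locally uniform convergence. Such convergence implies that of the Laplace transforms, and hence of the measures $\nu$.

\begin{Lemma}\label{basic}
With $B=\log(2\sqrt{1+b})$ we have $N\Phi(\lambda t)\le\log\mathcal{R}F(t)+B$.
\end{Lemma}

\pf On the half-line $z\Phi'(\lambda t)\ge0$ we have $N\Phi(\lambda t+\lambda z)\ge N\Phi(\lambda t)-bz^2/2$. Keep only this half-line in (\ref{RGF}). \qed

\begin{Lemma}\label{apriori}
At a fixed point, $\Phi\le B/(N-1)$ and $F^N\le8N$. Moreover $F(t)>\frac12$ for some $|t|\le2\lambda R_0/(1-\lambda)$, where $R_0=\sqrt{2\log(64N)}$.
\end{Lemma}

\pf By Lemma~\ref{basic}, $\Phi(t)\le N^{-m}\Phi(\lambda^{-m}t)+B/(N-1)$. The first term has a nonpositive upper limit as $m\to\infty$, by (\ref{subG}) and $b>1$. Thus $F^N\le e^{2B}\le8N$.

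If $F\le\frac12$ on $[-R,R]$, then for $|t|\le R/\lambda-R_0$ we get
\[
F(t)\le2^{-N}+8N\gamma(|z|>R_0)\le\tfrac12.
\]
Starting from $R=2\lambda R_0/(1-\lambda)$ and iterating would give $F\le\frac12$ everywhere. But $\sup F\le(\sup F)^N$ forces $\sup F\ge1$. \qed

\medskip
With norms and inner product taken with respect to $\gamma_*$, let
\[
\mathcal{E}(F)=\langle F^N,T(F^N)\rangle\,/\,\|F\|_{N+1}^{2N}.
\]
This does not depend on the normalization of $F$.

\begin{Proposition}\label{grad}
Along a tight trajectory, $\mathcal{E}$ increases strictly at each step which does not start at a fixed point. A tight trajectory as $n\to\infty$, and any continuum limit as $n\to-\infty$, is precompact, and all its limit points are fixed points. If there are finitely many fixed points, it converges.
\end{Proposition}

\pf We first bound the functions $F_n$. For a tight trajectory, $Z(\nu_n)$ is bounded by Lemma~\ref{closed}. So $\Psi_{\mu_n}\le C(1+t^2)$ by (\ref{subG}), and $\Psi_{\mu_n}(\lambda t)\le N^{-1}\Psi_{\mu_{n+1}}(t)+C$ by Lemma~\ref{basic}. Iterating as in Lemma~\ref{apriori} gives $\Psi_{\mu_n}\le C$. Since $\Psi_{\mu_n}(0)=0$, the $F_n=e^{\Psi_{\mu_n}}$ are bounded and precompact.

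For a continuum limit, discard the last term so that (\ref{subG}) applies to all terms, and normalize so that $F_{n+1}=\mathcal{R}F_n$. Lemma~\ref{basic} gives $\Phi_n(t)\le C+C'b^{n}t^2$, where $C'$ does not depend on the remaining free constant. Choose $n_0$ with $C'b^{n_0+1}\le(1-\lambda)^2/4$, and fix that constant by $F_{n_0}(0)=1$. Suppose $n<n_0$ and $F_n\le\frac12$ on $[-R,R]$. If $|t|\le R$ and $|t+z|>R/\lambda$, then $|z|>(\lambda^{-1}-1)R$ and $|t+z|\le|z|/(1-\lambda)$. Hence, for $R$ large and $|t|\le R$,
\[
F_{n+1}(t)\le\tfrac14+\int_{|z|>(\lambda^{-1}-1)R}e^{NC+z^2/4}\,\gamma(\dd z)\le\tfrac12 .
\]
This would propagate to $n_0$, which is impossible. So each $F_n$ with $n\le n_0$ exceeds $\frac12$ somewhere in $[-R,R]$, and the sequence is precompact.

Now let $F'=\mathcal{R}F$ and $Q(F)=\langle F^N,T(F^N)\rangle$. The Cauchy--Schwarz inequality for the positive operator $T$, and H\"older's inequality, give
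\[
\|F'\|_{N+1}^{2N+2}=\langle F'^N,T(F^N)\rangle^2\le Q(F')Q(F),\qquad Q(F)=\langle F^N,F'\rangle\le\|F\|_{N+1}^N\|F'\|_{N+1}.
\]
Therefore $\mathcal{E}(F')\ge\|F'\|_{N+1}^2/Q(F)\ge\mathcal{E}(F)$, with equality only if $F'\propto F$.

By the bounds above, $\mathcal{E}(F_n)$ is finite for large $|n|$, and dominated convergence applies along convergent subsequences. The monotone sequence $\mathcal{E}(F_n)$ has a limit. So any limit point $F$ satisfies $\mathcal{E}(\mathcal{R}F)=\mathcal{E}(F)$ and is a fixed point. It follows that the distance between consecutive $\nu_n$ tends to zero, which gives the last statement. \qed

\medskip
Corollary~\ref{cor} follows from this proposition and the three theorems.

\section{Comparison with the Ising model and triviality}

\subsection{The extremal property}

\begin{Lemma}\label{compare}
Let $\nu_{-n},\ldots,\nu_0$ be a trajectory with $n\ge1$ and $L_{\nu_0}$ finite. Let $\rho$ be a probability measure carried by two points. If $RG^n\rho$ and $\nu_0$ have the same first three moments, then $L_{RG^n\rho}\le L_{\nu_0}$ on $\R$.
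\end{Lemma}

\pf Call a signed measure or a function \emph{good} if it has at most four sign changes, and has the pattern $+-+-+$ when it has four. The Laplace transform of a good measure is good. For every $c>0$, the measure $\nu_{-n}-c\rho$ is good, since it can only be negative at two points.

Let $\mu_j$ and $\tilde\mu_j$ be the smoothed versions of $\nu_j$ and $RG^{n+j}\rho$. Then $L_{\mu_j}-cL_{\tilde\mu_j}$ is good for $j=-n$ and all $c>0$. By (\ref{RGmu}), the density of $\mu_{j+1}-c\tilde\mu_{j+1}$ has the sign of $L_{\mu_j}(\lambda x)-c'L_{\tilde\mu_j}(\lambda x)$ for some $c'>0$. By induction, the continuous density $f$ of $\mu_0-\tilde\mu_0$ is good.

It is also orthogonal to cubic polynomials. So either $f=0$, or $f$ changes sign at exactly four points $y_i$ and has the sign of $\prod(x-y_i)$. For $t\neq0$, the difference between $e^{tx}$ and its cubic interpolant at the $y_i$ has that same sign. Thus $\int e^{tx}f(x)\,\dd x\ge0$. \qed

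\subsection{A convexity property of the susceptibility}

Let $\rho_a=\frac12(\delta_a+\delta_{-a})$ with $a>0$. We say that $\nu$ is of \emph{Ising type} if it comes from some $\rho_a$ by finitely many applications of $\mathsf{C}$ and of multiplications by $e^{\tau x^2/2}$ with $\tau\ge0$, followed by normalization. It is then even, and charges all points of an arithmetic progression from some $-M$ to $M$.

Let $K=\log L_\nu$. The tilt of $\nu$ by $e^{hx}$ has mean $y=K'(h)$ and variance $r=K''(h)$. We regard $r$ as a function of $s=y^2\in[0,M^2]$. It is positive except at $s=M^2$, where it vanishes.

It is also analytic on the closed interval. At $s=0$ this follows from evenness. At the other end, let $\xi=e^{-\ell h}$, where $\ell$ is the step of the progression. Then $y$ and $r$ are analytic in $\xi$ near $0$, and $\dd y/\dd\xi\ne0$ there.

\begin{Lemma}\label{convex}
For measures of Ising type, $r$ is a convex function of $s$.
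\end{Lemma}

\pf For $\rho_a$ we have $r=a^2-s$. The map $\mathsf{C}$ replaces $r(s)$ by $r(\lambda^2s)/b$, which preserves convexity.

Along the family $e^{\tau x^2/2}\nu$ we have $\partial_\tau K=\frac12(K''+K'^2)+{\rm const}$. The Legendre transform $\Gamma(y)$ of $K$ therefore satisfies $\partial_\tau\Gamma=-\frac12(r+y^2)+{\rm const}$. Since $\Gamma''=1/r$, we obtain
\begin{equation}\label{req}
2\,\partial_\tau r=r^2w,\qquad w=2+r_{yy}=2+2r_s+4s\,r_{ss}.
\end{equation}
Using $\partial_h=r\partial_y$, the cumulants of the tilted measure satisfy $r^2w=\kappa_4+2\kappa_2^2-\kappa_3^2/\kappa_2$. This is the variance of $(X-y)^2$ after regression on $X$, so $w\ge0$.

Differentiating (\ref{req}) twice, $q=r_{ss}$ satisfies
\begin{equation}\label{qeq}
2\,\partial_\tau q=4sr^2q_{ss}+(10r^2+16s\,rr_s)\,q_s+(24rr_s+2rw)\,q+2r_s^2w .
\end{equation}
The coefficients are bounded and the last term is nonnegative. At a minimum of $q(\cdot,\tau)$ on $[0,M^2]$, the sum of the first two terms is nonnegative. This is clear in the interior. At $s=0$ the sum equals $10r^2q_s\ge0$, and at $s=M^2$ it vanishes because $r=0$. The maximum principle, applied to $e^{-C\tau}q$, shows that $q\ge0$ is preserved. \qed

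\medskip
Being convex and vanishing only at the right endpoint, $r$ is strictly decreasing. Hence $\kappa_4(\nu)=2r(0)^2r_s(0)<0$ and $K(h)\le\kappa_2(\nu)h^2/2$. Define the coupling
\[
g(\nu)=-\kappa_4/\kappa_2^4=-2r_s(0)/r(0)^2 .
\]
From $w(0)\ge0$ we get $g\le2/\kappa_2^2$. The map $\mathsf{C}$ multiplies $g$ by $N\lambda^4$. By (\ref{req}), $\partial_\tau g=-w_s(0)=-6q(0)\le0$.

\begin{Lemma}\label{ising}
Let $\epsilon\le0$ and $v>0$. If $\kappa_2(RG^n\rho_{a_n})\ge v$ for all $n$, then $g(RG^n\rho_{a_n})\to0$.
\end{Lemma}

\pf We may assume $v\le1$. We have $0\le\partial_\tau\kappa_2=\kappa_2^2+\frac12\kappa_4\le\kappa_2^2$, and $\tau$ runs from $0$ to $b-1$ in one RG step. Therefore
\[
1/\kappa_2(RG\,\nu)-1\ge b\,(1/\kappa_2(\nu)-1).
\]
So $\kappa_2\ge v$, and thus $g\le2/v^2$, at all earlier steps as well. Moreover $g$ decreases along each trajectory, since $N\lambda^4\le1$.

Suppose the final value of $g$ is at least $g_0>0$ for infinitely many $n$. Then $g\ge g_0$ and $\kappa_2\le\sqrt{2/g_0}$ all along these trajectories. As their lengths tend to infinity, we can select steps in which $\int_0^{b-1}q(0,\tau)\,\dd\tau\to0$.

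In these steps the normalization $Z=\exp(\frac12\int\kappa_2\,\dd\tau)$ is bounded. So a subsequence of the measures $\mathsf{C}\nu$ converges, together with its multiples by $e^{\tau x^2/2}$ for $\tau<b-1$ and their Laplace transforms. The limit satisfies (\ref{qeq}) near $s=0$, with $q\ge0$ and $q(0,\tau)=0$. In particular $q_s(0,0)\ge0$, and (\ref{qeq}) at $s=\tau=0$ gives $r_s^2w\le0$.

But $r_s\ne0$ there, because $g\ge g_0$. Also $w=2+\kappa_4/\kappa_2^2\ge2-2/N>0$, because at $\tau=0$ the spin is a sum of $N$ independent copies. This is a contradiction. \qed

\begin{Lemma}\label{match}
Let $n\ge1$, $v>0$ and $\kappa\le0$. There are $a>0$ and $h\ge0$ such that the tilt of $RG^n\rho_a$ by $e^{hx}$ has variance $v$ and third cumulant $\kappa$.
\end{Lemma}

\pf The measure $RG^n\rho_a$ is the law of $a(N\lambda)^{-n}\sum s_i$ for $N^n$ spins $s_i=\pm1$ with weight $e^{a^2H(s)}$. Here $H$ is a positive combination of the squares of all block sums, so it is maximal only at the two constant configurations. The variance tends to $0$ as $a\to0$ and to $\infty$ as $a\to\infty$. Let $a_0$ be the largest $a$ at which it equals $v$.

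For $a\ge a_0$, the strict monotonicity of $r$ gives a unique $h(a)\ge0$ at which the tilted variance is $v$, and $h(a)$ is continuous. The third cumulant vanishes at $a_0$.

As $a\to\infty$, the nonconstant configurations have probability $O(e^{-ca^2})$, uniformly in $h\ge0$. Let $M=a\lambda^{-n}$ and let $\theta\le\frac12$ be the probability of $-M$. Then $4M^2\theta(1-\theta)=v+o(1)$. The third cumulant is
\[
-8M^3\theta(1-\theta)(1-2\theta)+o(1)\longrightarrow-\infty .
\]
The intermediate value theorem concludes the proof. \qed

\subsection{Proof of Theorem~\ref{thm1}}

Since $RG$ preserves Gaussian measures, we may discard the last term of the continuum limit and assume that $\nu_0$ satisfies (\ref{subG}). It suffices to prove that the third cumulant $\kappa$ of $\nu_0$ vanishes. Indeed the same then holds for all tilts of $\nu_0$, so $\log L_{\nu_0}$ is quadratic, and the argument applies equally to each earlier term.

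Suppose $\kappa\ne0$. By reflection we may take $\kappa<0$. Let $v>0$ be the variance of $\nu_0$. For each $n$, Lemma~\ref{match} provides $\omega_n=RG^n\rho_{a_n}$ and $h_n>0$. Write $K_n=\log L_{\omega_n}$ and $y_n=K_n'(h_n)$.

After a translation, the tilt of $\omega_n$ has the same first three moments as $\nu_0$. It is still the image under $RG^n$ of a measure with two atoms. Lemma~\ref{compare} and (\ref{subG}) therefore give
\begin{equation}\label{dom}
K_n(h_n-t)-K_n(h_n)+ty_n\le C(1+t^2)\qquad(t\in\R),
\end{equation}
with $C$ independent of $n$.

Let $r$ be the variance function of $\omega_n$. We have $\kappa=2y_nv\,r_s(y_n^2)$. By convexity, for $0\le y\le y_n$,
\[
r(y^2)\ge v+\frac{|\kappa|}{2y_nv}(y_n^2-y^2)\ge v+\frac{|\kappa|}{2v}(y_n-y).
\]
Hence $h_n=\int_0^{y_n}\dd y/r\le C\log(2+y_n)$. Take $t=h_n+1$ in (\ref{dom}). Since $K_n$ is even and $K_n(h_n)\le h_ny_n$, we find
\[
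K_n(1)+y_n\le C\log^2(2+y_n).
\]
So $y_n$ and $K_n(1)$ are bounded, and therefore so is $\kappa_2(\omega_n)\le2e^{K_n(1)}$. Also $\kappa_2(\omega_n)\ge v$. Convexity and Lemma~\ref{ising} now give
\[
|\kappa|\le2y_nv\,|r_s(0)|=y_nv\,g(\omega_n)\,\kappa_2(\omega_n)^2\longrightarrow0,
\]
a contradiction. \qed

\section{Uniqueness of the infrared fixed point for small $\epsilon$}

We prove Theorem~\ref{thm2}. Fix $N$ and let $\epsilon\downarrow0$ along a sequence. We rescale the variable so that $\gamma_*$ does not depend on $\lambda$. Then $T$ is compact on $L^2$ and continuous in $\lambda$ for the operator norm.

By Lemma~\ref{apriori}, fixed points $F$ are uniformly bounded and precompact. Their limits are fixed points at $\epsilon=0$. By Theorem~\ref{thm1}, such a limit is either $1$ or the Gaussian function $F_*$ associated with $\delta_0$.

The difference $h=F-\tilde F$ of two fixed points satisfies
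\[
h=T(Ah),\qquad A=\frac{F^N-\tilde F^N}{F-\tilde F},
\]
and $A$ is uniformly bounded. Nelson's inequality~\cite{Nelson} states that $\|Tu\|_{q'}\le\|u\|_q$ when $q'-1=(q-1)/\lambda^2$. Iterating it, we get
\begin{equation}\label{hyper}
\|h\|_q\le C_q\|h\|_2\qquad{\rm for\ all\ }q<\infty .
\end{equation}

Suppose first that $F\ne\tilde F$ both tend to $F_*$. By compactness of $T$, a subsequence of $h/\|h\|_2$ converges to a nonzero solution of $h=NT(F_*^{N-1}h)$. Then $h/F_*\in L^2(F_*^{N+1}\gamma_*)$ is an eigenfunction of $u\mapsto T(F_*^Nu)/F_*$ with eigenvalue $1/N$. This is a Mehler operator with parameter $1/(N\lambda)=N^{-3/4}$. Its eigenvalues $N^{-3j/4}$ never equal $1/N$. So $\delta_0$ is the only fixed point near $F_*$.

Suppose next that $F=1+f$ with $f\ne0$ and $f\to0$. By (\ref{hyper}) with $\tilde F=1$,
\[
(1-NT)f=\tbinom N2T(f^2)+O(\|f\|_2^3)\qquad{\rm in\ }L^2 .
\]
Let $e$ be the normalized Hermite polynomial of degree four, and set
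\[
a=\langle f,e\rangle,\qquad \theta=N\lambda^4-1>0,\qquad c=\lambda^4\tbinom N2\langle e^2,e\rangle>0 .
\]
On $e^\perp$ the operator $1-NT$ has a uniformly bounded inverse. Hence $f=ae+O(a^2)$ and $a\neq 0$. Projecting on $e$ gives $\theta a+ca^2=O(a^3)$, so $a=-\theta/c+O(\theta^2)$.

If $1+\tilde f$ is another such fixed point, then $h=f-\tilde f$ satisfies
\[
(1-NT)h=\tbinom N2T\big((f+\tilde f)h\big)+O(\theta^2\|h\|_2).
\]
So $h=\beta e+O(\theta\|h\|_2)$ with $\beta=\langle h,e\rangle$. Projecting on $e$,
\[
0=\theta\beta+c(a+\tilde a)\beta+O(\theta^2\beta)=-\theta\beta+O(\theta^2\beta).
\]
For small $\theta$ this forces $\beta=0$, and hence $h=0$. \qed

\section{The fixed points for large $p$}

In this section $d$ and $[\phi]$ are fixed, $D=d/[\phi]$ is not an integer, and $J=\lfloor D\rfloor$. Thus $N=\lambda^{-D}$, $N\lambda^J\to\infty$ and $N\lambda^{J+1}\to0$. We argue along arbitrary sequences $p\to\infty$, passing to subsequences when needed. We work with $\mu$, which has the same weak limits as $\nu$ because $b\to\infty$.

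Let $\psi_j$ denote the Taylor coefficients of $\Psi_\mu$ at $0$. There is an absolute constant $t_0>0$ such that $\Psi_\mu\le\log3$ on $\R$ implies $|L_\mu-1|\le\frac12$ on the complex disc $|t|\le t_0$. In that case $\Psi_\mu$ is holomorphic on the disc and $|\psi_j|\le Ct_0^{-j}$.

\subsection{The limiting shapes}

Let $\mu$ be a fixed point. Lemma~\ref{apriori} gives $\Phi\le o(1)$, and $\Phi>-\log2$ at a point which tends to $0$. The convexity of $\Phi+t^2/2$ then implies $\Phi(0)\ge-\log2-o(1)$. So for large $p$,
\begin{equation}\label{unif}
\Psi_\mu\le\log3,\qquad G:=\frac{\dd\mu}{\dd\gamma}=\frac{F(\lambda x)^N}{F(0)}\le24N .
\end{equation}
In particular fixed points are tight, and their moments converge whenever they converge weakly.

\begin{Lemma}\label{shape}
Along a subsequence, either $\mu=\gamma$, or $\mu\to\gamma_k$ for some $k\le k_*$. In the second case let $A=N\lambda^{2k}$ and $W(x)=\frac12x^2-N\Psi_\mu(\lambda x)$. Then $W/A$ converges locally uniformly on $\mathbb{C}$ to $\frac{k!}{(2k)!}(H_k^2-H_k(0)^2)$.
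\end{Lemma}

\pf Let $\mu\to\mu_\infty$. We have $G\propto e^{-P}$, where $P(x)=\sum_{j\ge1}P_jx^j$ and $P_j=-N\lambda^j\psi_j$. The sum over $j>J$ tends to zero locally uniformly. Let $M=\max_{j\le J}|P_j|$.

\smallskip\noindent{\bf 1st case:} $M\to\infty$. Then $P/M$ tends to a nonconstant polynomial $\Pi$ of degree at most $J$. If $\Pi(x')<\Pi(x)$, a small neighborhood of $x$ has negligible mass compared with one of $x'$. So $\mu_\infty$ is carried by the global minima of $\Pi$. Hence $\Pi$ has even degree $2m$, and $\mu_\infty$ has $k\le m$ atoms.

Let $j_0$ be the first order at which the moments of $\mu_\infty$ and $\gamma$ differ. The square of a polynomial of degree $k$ vanishing on the atoms shows that $j_0\le2k$. Now $|P_{j_0}|$ is of order $N\lambda^{j_0}$, so $P_j=o(M)$ for $j>j_0$. This gives $2m\le j_0$. Therefore $j_0=2k=2m\le J$ and $\mu_\infty=\gamma_k$. Finally, $\Pi$ has degree $2k$ and is minimal at the $k$ zeros of $H_k$, which identifies the limit of $W/A$.

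\smallskip\noindent{\bf 2nd case:} $M$ is bounded. Then $P$ tends to a polynomial $\Pi$ of degree at most $J$, and $\mu_\infty=e^{-\Pi-c}\gamma$ for a constant $c$. Since $\psi_j=O(1/(N\lambda^J))$ for $j\le J$, the moments of $\mu_\infty$ are Gaussian up to order $J$. Thus
\[
\int(\Pi+c)(1-e^{-\Pi-c})\,\dd\gamma=0 .
\]
The integrand is nonnegative, so $\Pi=0$. Hence $P\to0$ and $G\to1$ locally uniformly. We must show that $G=1$.

For $|x|\le t_0/(2\lambda)$ we have $|P'(x)|\le C(1+|x|)^J$. Together with $\int G(x+z)\gamma(\dd z)=e^{\Psi_\mu(x)}\le3$, this gives $G\le C(1+|x|)^J$ for $|x|\le t_0/(3\lambda)$. For larger $|x|$, (\ref{unif}) gives $G\le C|x|^D$. So $G\le C(1+|x|)^D$ everywhere, and $\xi=\|G-1\|_{L^2(\gamma)}\to0$.

Let $f_j=\int H_j\,\dd\mu$, so that $|f_j|\le\sqrt{j!}\,\xi$ for $j\ge1$. Put
\[
\ell(x)=N(e^{\Psi_\mu(\lambda x)}-1)=\sum_{j\ge1}\ell_jx^j,\qquad \ell_j=N\lambda^jf_j/j!,\qquad \theta=\max_{j\le J}|\ell_j|+N\lambda^{J+1}\xi .
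\]
Then $\theta\to0$, and the terms with $j>J$ add up to $O(N\lambda^{J+1}\xi\,|x|^{J+1}e^{\lambda^2x^2})$. Since $e^{-P}=(1+\ell/N)^N$, Taylor's formula gives $|e^{-P}-1-\ell|\le\ell^2\max(1,e^{-P})$. With the polynomial bound on $G$ we obtain, in $L^2(\gamma)$,
\[
G-1=\ell-\int\ell\,\dd\gamma+O(\theta^2).
\]
Hence $\xi=O(\theta)$ and $N\lambda^{J+1}\xi=o(\theta)$. For $1\le j\le J$, the $j$-th Hermite coefficient of the left-hand side is $\ell_j/(N\lambda^j)=o(\theta)$. So the polynomial $\sum_{j\le J}\ell_jx^j$ is $o(\theta)$. Altogether $\theta=o(\theta)$, which means that $\theta=0$ and $G=1$ for large $p$. \qed

\subsection{Large fields and the Laplace method}\label{laplace}

Let $k\le k_*$ and $A=N\lambda^{2k}$, a positive power of $N$. Call a finitely supported probability measure $\rho$ \emph{admissible of order $k$} if $\psi_j(\rho)=0$ for $j<2k$, $\psi_{2k}(\rho)<0$, and $\Psi_\rho(t)<0$ for $t\ne0$. An example is $\gamma_k$.

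For such a $\rho$, let $\mathcal{M}(\rho)$ be the set of probability measures $\mu$ with
\[
\Psi_\mu\le\log3,\qquad \Psi_\mu(t)\le-c_1\ \ {\rm for}\ |t|\ge t_1,\qquad \Big|\int x^j\,\dd(\mu-\rho)\Big|\le\eta\ \ {\rm for}\ j\le2k .
\]
This set is convex and weakly compact. The constants do not depend on $p$, and are chosen in the following order. Take $\eta<1$ so small that the first and third conditions imply $\psi_{2k}(\mu)\le\frac12\psi_{2k}(\rho)$. Take $t_1<t_0$ so small that they also imply $\sum_{j\ge2k}\psi_j(\mu)t^j\le\frac14\psi_{2k}(\rho)t^{2k}$ for $|t|\le t_1$. Take $c_1\in(0,\log2]$ such that $\Psi_\rho\le-2c_1$ for $|t|\ge t_1$.

Let $\mu\in\mathcal{M}(\rho)$ and $\Lambda\in\R^{2k-1}$. Let $\Psi^\Lambda$ be obtained from $\Psi_\mu$ by replacing $\psi_j$ with $\Lambda_j$ for $1\le j<2k$, on the interval $|t|\le t_1$ only. Set $W=\frac12x^2-N\Psi^\Lambda(\lambda x)$. If $\Lambda_j=O(\lambda^{2k-j})$, then for a fixed large $R$ and all large $p$,
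\begin{equation}\label{far}
W(0)=0,\qquad W(x)\ge\tfrac12x^2+A\quad{\rm for}\ |x|\ge R .
\end{equation}
Indeed $W-\frac12x^2$ is at least $A(cx^{2k}-C|x|^{2k-1})$ for $1\le|x|\le t_1/\lambda$, and at least $c_1N$ beyond.

Suppose in addition that $U=W/A$ converges locally uniformly on $\mathbb{C}$ to $c\,\omega^2+{\rm const}$. Here $c>0$ and $\omega=\prod_{i=1}^k(x-y_i)$, with distinct real $y_i$. Let $I_i$ be small fixed intervals around the $y_i$ on which this limit has a positive second derivative. The Laplace method then gives the following for the probability measure proportional to $e^{-W}\dd x$.
\begin{itemize}
\item Outside $\bigcup I_i$ its density with respect to $\gamma$ is $O(e^{-c'A})$, with $c'>0$.
\item Conditioned on $I_i$ and centered at the minimum of $W$ there, it is asymptotically Gaussian with variance $1/(AU''(y_i))$, in the sense of rescaled densities and moments.
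\item The mass of $I_i$ is proportional to $(1+o(1))\,e^{-\min_{I_i}W}/|\omega'(y_i)|$.
\end{itemize}

\begin{Lemma}\label{inM}
Fixed points which converge to $\gamma_k$ belong to $\mathcal{M}(\gamma_k)$ for large $p$.
\end{Lemma}

\pf By (\ref{unif}) and convergence, only the bound $\Psi_\mu(t)\le-c_1$ for $|t|\ge t_2$ needs proof, where $t_2$ is any fixed number. Lemma~\ref{shape} gives $\psi_j=O(\lambda^{2k-j})$, which determines an $R$ as in (\ref{far}). Choose $t_2$ such that $e^{R|t|-t^2/2}\le\frac18$ for $|t|\ge t_2$.

Suppose $e^{\Psi_\mu(t)}\ge\frac12$ for some $|t|\ge t_2$, and take such a $t$ with $|t|$ minimal. The inequality in (\ref{far}) then holds for $R\le|x|\le|t|/\lambda$, so $G=o(1)$ there. Using (\ref{unif}) for larger $|x|$,
\[
e^{\Psi_\mu(t)}=\int G(t+z)\,\gamma(\dd z)\le e^{R|t|-t^2/2}+o(1)+24N\gamma\big(|z|\ge(\lambda^{-1}-1)t_2\big)<\tfrac12 .
\]
This is a contradiction. \qed

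\medskip
So (\ref{far}) and the three Laplace estimates apply to such fixed points, with $\Lambda_j=\psi_j$ and $\omega=H_k$.

\subsection{Uniqueness}

\begin{Lemma}\label{unique}
If two fixed points $\mu$ and $\tilde\mu$ both converge to $\gamma_k$, then $\mu=\tilde\mu$ for large $p$.
\end{Lemma}

\pf Write $\delta$ for the difference between a quantity for $\mu$ and the same quantity for $\tilde\mu$. Let $w_i=\mu(I_i)$, which tends to the weight $w_i^\infty>0$ of $x_i$ in $\gamma_k$. Let $U_\infty$ be the limit of $U$, and set
\[
\varrho=\max_i|\delta w_i|+\|\delta U\|_{C^2[-R,R]}+\sup_{t\in\mathbb{C},\,|t|\le t_0}|\delta\Psi|+\sup_{\R}|\delta e^{\Psi}| .
\]
Then $\varrho\to0$. We will show that $\varrho=o(\varrho)$.

On $[-R,R]$ we have $|\delta W|\le A\varrho$. Outside it, (\ref{far}) gives $|\delta e^{N\Psi(\lambda x)}|\le N\varrho e^{-A/2}$. So outside $\bigcup I_i$, the density of $\mu-\tilde\mu$ with respect to $\gamma$ is $O(N^Ce^{-cA}\varrho)=o(\varrho)$.

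In each $I_i$, interpolate linearly between $\tilde W$ and $W$, and let ${\bf E}_i$ be the normalized expectation on $I_i$. Along this path the derivative of $\log\int_{I_i}e^{-W}$ is
\[
-A\,{\bf E}_i\delta U=-A\big(\delta U(x_i)+o(\varrho)\big).
\]
Since $\delta\log w_i=O(\varrho)$ and $A\to\infty$, it follows that
\begin{equation}\label{values}
\delta U(x_i)-\delta U(x_j)=o(\varrho)\qquad{\rm for\ all\ }i,j.
\end{equation}
The derivative of ${\bf E}_if$ along the path is $-A\,{\rm Cov}_i(f,\delta U)$. Expanding both functions at the minimum, this equals $f'(x_i)\xi_i+o(\varrho)\|f\|_{C^2(I_i)}$, where $\xi_i=-\delta U'(x_i)/U_\infty''(x_i)$. Therefore
\begin{equation}\label{lin}
\delta\!\int f\,\dd\mu=\sum_i\big(f(x_i)\,\delta w_i+w_i^\infty f'(x_i)\,\xi_i\big)+o(\varrho).
\end{equation}
This holds for polynomials. It holds uniformly for $f=e^{tx}$ with $t$ in the disc, and for $f=e^{tx-t^2/2}$ with $t\in\R$.

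Next, $\delta U=-\sum_j\lambda^{j-2k}\delta\psi_j\,x^j$, and the terms with $j>2k$ are $O(\lambda\varrho)$ in $C^2[-R,R]$. So the remaining coefficients are $O(\varrho)$, which gives $\delta\psi_j=O(\lambda\varrho)$ for $j<2k$. The left-hand side of (\ref{lin}) is thus $o(\varrho)$ for polynomials of degree less than $2k$. Such polynomials have arbitrary values and derivatives at the $x_i$. Hence $\delta w_i$ and $\xi_i$ are $o(\varrho)$.

By (\ref{lin}) again, the last two terms of $\varrho$ are $o(\varrho)$. In particular $\delta\psi_{2k}=o(\varrho)$. Up to $o(\varrho)$, the function $\delta U$ is now a polynomial of degree less than $2k$. It vanishes at $0$, its derivative at the $x_i$ is $o(\varrho)$, and it satisfies (\ref{values}). By Hermite interpolation it is $o(\varrho)$. So $\varrho=o(\varrho)$, and $\varrho=0$ for large $p$. \qed

\subsection{Construction of trajectories}

Write $\psi(\mu)=(\psi_1,\ldots,\psi_{2k-1})$. For $m\in\R^{2k-1}$ in a small closed ball there is a unique measure $\rho_m$ with $k$ atoms such that $\psi(\rho_m)=m$. Its atoms $y_i$ and weights $w_i$ depend smoothly on $m$, and $\rho_0=\gamma_k$. (In this subsection $\rho_m$ always has this meaning.)

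Let $\rho$ be admissible of order $k$ and let $\mu\in\mathcal{M}(\rho)$. Choose $\Lambda=\Lambda(\mu,m)$ in \S\ref{laplace} so that
\[
W'(y_i)=0\quad{\rm for\ all\ }i,\qquad W(y_i)+\log\big(w_i|\omega'(y_i)|\big)\ \ \hbox{does not depend on }i .
\]
These $2k-1$ linear conditions have a unique solution, by Hermite interpolation. They force $U=|\psi_{2k}(\mu)|\,\omega^2+{\rm const}+o(1)$, uniformly in $\mu$ and $m$. In particular $\Lambda_j=O(\lambda^{2k-j})$.

Let $S(\mu,m)$ be the probability measure proportional to $e^{-W}\dd x$. Both $S$ and $\Lambda$ are continuous in $(\mu,m)$, and we have the following properties.
\begin{itemize}
\item[(a)] If $\psi(\mu)=\Lambda(\mu,m)$, then $S(\mu,m)$ is the image of $\mu$ under (\ref{RGmu}).
\item[(b)] Uniformly, $\Lambda(\mu,m)=o(1)$ and $\psi(S(\mu,m))=m+o(1)$.
\item[(c)] Suppose $\rho_{m^*}$ is admissible of some order. Then $S(\mu,m)\in\mathcal{M}(\rho_{m^*})$ for $m$ in a fixed ball around $m^*$ and $p$ large.
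\end{itemize}
Property (a) holds by definition. The Laplace estimates show that $S(\mu,m)$ tends to $\rho_m$, and that its Laplace transform is at most $e^{R|t|}+o(1)e^{t^2/2}$. This gives (b) and (c).

\begin{Lemma}\label{exist}
For large $p$ there is a trajectory $(\mu_n)_{n\ge0}$ in $\mathcal{M}(\gamma_k)$ whose initial law $\nu_0$ has $k$ atoms.
\end{Lemma}

\pf Let $\mathcal{B}$ be a small closed ball around $0$ as in (c). On the compact convex set of sequences $(\mu_n,m_n)_{n\ge0}$ in $\mathcal{M}(\gamma_k)\times\mathcal{B}$, define a continuous map by
\begin{equation}\label{schauder}
\hat\mu_{n+1}=S(\mu_n,m_{n+1}),\qquad \hat m_n=m_n-\psi(\hat\mu_n)+\Lambda(\mu_n,m_{n+1}).
\end{equation}
For $\hat\mu_0$ we take the smoothed version of $\rho_{m_0}$. As $\sigma\to1$, it too lies in $\mathcal{M}(\gamma_k)$ and satisfies $\psi(\hat\mu_0)=m_0+o(1)$.

By (b) and (c) the map sends the set into itself. The Schauder--Tychonoff theorem gives a fixed sequence. It satisfies $\psi(\mu_n)=\Lambda(\mu_n,m_{n+1})$, so it is a trajectory by (a). \qed

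\begin{Lemma}\label{connect}
Let $1\le j<k\le k_*$. For large $p$ there is a trajectory $(\mu_n)_{n\in\mathbb{Z}}$ which lies in $\mathcal{M}(\gamma_k)$ for $n<0$ and in $\mathcal{M}(\gamma_j)$ for $n>0$.
\end{Lemma}

\pf Fix a small $\theta>0$. The $k$-point Gauss quadrature of $(1-\theta)\gamma+\theta\gamma_j$ is of the form $\rho_{m^*}$, and it is admissible of order $j$.

We apply (\ref{schauder}) to two-sided sequences. For $n<0$ use the sets of order $k$, and for $n>0$ those of order $j$. Take $\mu_0\in\mathcal{M}(\rho_{m^*})$, and let $m_0\in\R^{2k-1}$ range over a small ball around $m^*$, with its coordinates of index $2j$ and higher frozen. The maps $S$ and $\Lambda$ are of order $k$ when applied to $\mu_n$ with $n<0$, and of order $j$ when $n\ge0$. The formula for $\hat m_0$ is used only for the first $2j-1$ coordinates, in which $m^*$ vanishes. As before, the set is mapped into itself and a fixed sequence solves (\ref{RGmu}).

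It remains to check that each $\mu_n$ is the smoothed version of a probability measure. Suppose $\mu$ is a mixture of Gaussians of variance $v\le1/b$. Expanding $L_\mu^N$ in (\ref{RGmu}) shows that $\mu'$ is a mixture of Gaussians of variance $1/(1+b-bv)$. Starting from $v=0$, these variances increase to $1/b$. As the trajectory extends backwards indefinitely, each $\mu_n$ is such a mixture for every $v<1/b$. By L\'evy's continuity theorem it is one for $v=1/b$. \qed

\subsection{The spectrum}

\begin{Lemma}\label{spec}
At fixed points which converge to $\gamma_k$, for each fixed $n$, the ratio of $p^{-\Delta_n}$ to $\lambda^nA^{-\lfloor n/k\rfloor}$ is bounded above and below.
\end{Lemma}

\pf By Lemma~\ref{unique} and reflection, $\mu$ is even, so $L_\mu\ge1$. The operator ${\bf P}$ has finite trace, because $\int e^{\lambda x^2}\dd\mu<\infty$. Its Rayleigh quotient is
\[
\sum_{j\ge0}\frac{\lambda^j}{j!}\Big(\int x^jh\,\dd\mu\Big)^2\Big/\int h^2L_\mu(\lambda x)\,\dd\mu .
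\]
Let $l=\lfloor n/k\rfloor$, and let $y_i$ now be the minimum of $W$ in $I_i$.

For the upper bound, restrict to $h$ orthogonal in $L^2(\mu)$ to the polynomials of degree less than $n$. This subspace has codimension $n$. Let $Q$ be monic of degree $n$, with all its zeros among the $y_i$ and each $y_i$ of multiplicity at least $l$. For $j\ge n$, the difference between $x^j$ and its interpolant at the zeros of $Q$ is at most $|Q(x)|\binom jnX^{j-n}$, where $X=\max(|x|,R)$. By Cauchy--Schwarz and the Laplace estimates, the quotient is at most
\[
\sum_{j\ge n}\frac{\lambda^j}{j!}\binom jn^2\int Q^2X^{2(j-n)}\,\dd\mu\le(2\lambda)^n\int Q^2e^{2\lambda X^2}\,\dd\mu\le C\lambda^nA^{-l}.
\]

For the lower bound, let $h$ be a polynomial of degree at most $n$ with coefficient vector $u$. Let $\mathcal{G}$ be the Gram matrix of $1,\ldots,x^n$ in $L^2(\mu)$. The density of $\mu$ is at least $c\sqrt A$ within distance $A^{-1/2}$ of each $y_i$. Hence
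\[
u\cdot\mathcal{G}u\ge c\sum_i\sum_{m\le l}A^{-m}|h^{(m)}(y_i)|^2\ge cA^{-l}|u|^2,
\]
where the last step uses $k(l+1)>n$. The numerator of the quotient is therefore at least $c\lambda^n|\mathcal{G}u|^2\ge c\lambda^nA^{-l}\,u\cdot\mathcal{G}u$. The denominator is at most $2\,u\cdot\mathcal{G}u+O(e^{-cA})|u|^2\le3\,u\cdot\mathcal{G}u$. The min-max principle concludes the proof. \qed

\subsection{Conclusion of the proof of Theorem~\ref{thm3}}

By Lemmas~\ref{shape} and~\ref{unique}, for large $p$ every fixed point other than $\gamma$ is close to some $\gamma_k$ with $k\le k_*$, and there is at most one for each $k$. The moment condition in the definition of $\mathcal{M}(\gamma_k)$ excludes $\gamma$ and the fixed points close to $\gamma_j$ for $j\ne k$.

By Proposition~\ref{grad}, the trajectory of Lemma~\ref{exist} converges to a fixed point in $\mathcal{M}(\gamma_k)$. This is $\nu_k^*$. It is even by uniqueness, it equals $\delta_0$ for $k=1$, and it is not Gaussian for $k\ge2$. This proves (1) and (3).

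Lemma~\ref{spec} is the formula in (2). It gives $\Delta_{2k-1}\to d-[\phi]<d$ and $\Delta_{2k}\to2d-2k[\phi]>d$, whence the count of relevant directions.

For $j<k$, the trajectory of Lemma~\ref{connect} goes from $\nu_k^*$ to $\nu_j^*$, by Proposition~\ref{grad}. The same proposition shows that $\mathcal{E}$ is strictly larger at $\nu_j^*$ than at $\nu_k^*$. So no trajectory goes in the opposite direction. This proves (4). \qed

\end{document}
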